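\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rgp}{\rho^{\rm GP}}
\newcommand{\ngp}{n^{\rm GP}}

\begin{document}
\title{\bf Hard Spheres in a Trap:\\ Universality of the Corrections to the\\ Gross-Pitaevskii Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gross-Pitaevskii functional gives the energy of $N$ trapped bosons with scattering length of order $1/N$ up to an error $o(N)$. We prove that two repulsive interactions of finite range with the same scattering length, hard cores allowed, have the same low energy levels up to $O(1/N)$. For the ground state energy a corresponding bound holds uniformly up to the thermodynamic limit. It follows that Bogoliubov's correction to the energy and his excitation spectrum are correct for hard spheres in a trap, and we find exactly how fast an interaction must decay for the energy formula to hold. For homogeneous hard spheres we obtain Wu's logarithmic term in the Gross-Pitaevskii limit, and as an upper bound in the thermodynamic limit.
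\end{abstract}

\section{Introduction}

The energy of a dilute Bose gas is expected to depend on the interaction only through its scattering length, for several orders in the density. In a trap the leading order is the Gross-Pitaevskii (GP) energy. Lieb, Seiringer and Yngvason \cite{LSY} proved this for general repulsive interactions, hard cores included. The first correction is now also known, but only for integrable interactions. We show here that one interaction can be exchanged for another with the same scattering length at a cost below all the terms expected to be universal. Results for soft interactions then carry over to hard ones.

In units with $\hbar=2m=1$ the Hamiltonian is
\begin{equation}\label{ham}
H^{(N)}=\sum_{i=1}^N\bigl(-\nabla_i^2+V(x_i)\bigr)+\sum_{i<j}v(x_i-x_j).
\end{equation}
It is defined by its quadratic form on the symmetric $H^1$ functions of finite energy. Its eigenvalues, with multiplicity, are $E_0(v)\leq E_1(v)\leq\dots$, and $E^{\rm QM}=E_0(v)$. By an \emph{interaction} we mean a measurable, radial function $v:\R^3\to[0,\infty]$ that is integrable outside some ball and is not zero almost everywhere. Its scattering length $a$ is given by
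\begin{equation}\label{scatt}
8\pi a=\inf\Bigl\{\int_{\R^3}\bigl(2|\nabla f|^2+vf^2\bigr):\ 1-f\in\dot H^1(\R^3)\Bigr\}.
\end{equation}
For hard spheres, $v=\infty$ on $|x|<a$ and $v=0$ elsewhere. The trap $V\geq0$ is measurable, tends to infinity with $|x|$, and satisfies, for some $A$,
\begin{equation}\label{trap}
1+V(x)\leq A\,(1+V(x'))\qquad\text{if }|x-x'|\leq1.
\end{equation}
We also allow the particles to move on the unit torus, with $V=0$. Radial functions of $x_i-x_j$ are then evaluated at the distance on the torus.

In the {\bf GP limit} one fixes an interaction $v_*$ with scattering length $a_*$ and takes $v(x)=N^2v_*(Nx)$, so that $a=a_*/N$. Let
\begin{equation}
E^{\rm GP}=\min_{\|\phi\|_2=1}\int\bigl(|\nabla\phi|^2+V|\phi|^2+4\pi a_*|\phi|^4\bigr),
\end{equation}
with minimizing density $\rgp=|\phi|^2$ and Lagrange multiplier $\mu^{\rm GP}$. The main theorem of \cite{LSY} states that
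\begin{equation}\label{lsy}
E^{\rm QM}=NE^{\rm GP}+o(N)
\end{equation}
for every locally bounded confining $V$ and every $v_*$ decaying faster than $|x|^{-3}$.

The error in \eqref{lsy} was reduced to $O(1)$ in \cite{NNRT,BSS1}. Bogoliubov's theory of the next order was justified on the torus in \cite{BBCS} and in traps in \cite{BSS,NT}, and the third term on the torus was found in \cite{COSS}. In all these works $v_*$ is integrable and has compact support. Reichmann and Triay \cite{RT} allow, on the torus, even integrable $v_*$ with $\int_{|x|>s}v_*=O(s^{-1-\eps})$. For hard spheres a second order upper bound is known on the torus \cite{BCOPS}. In a trap we know of no second order result for them.

We shall use the theorem of Brennecke, Schlein and Schraven \cite[Theorem 1.1]{BSS}. Call a trap on $\R^3$ \emph{regular} if $V\in C^1$, $V(x+y)\leq C(V(x)+C)(V(y)+C)$, and $\nabla V$ grows at most exponentially. The harmonic trap is an example. Put $H^{\rm GP}=-\nabla^2+V+8\pi a_*\rgp-\mu^{\rm GP}$, and let $\omega_i^2$, $\omega_i>0$, be the nonzero eigenvalues of
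$(H^{\rm GP})^{1/2}(H^{\rm GP}+16\pi a_*\rgp)(H^{\rm GP})^{1/2}$. If $V$ is regular\footnote{It is also assumed in \cite{BSS} that $(H^{\rm GP}+1)^{-q}e^{-\alpha|x|}$ is Hilbert-Schmidt for $q>3/4$. This always holds, since the kernel of $(H^{\rm GP}+\mu^{\rm GP}+1)^{-q}$ is dominated by that of $(1-\nabla^2)^{-q}$.} and $v_*\in L^3$ has compact support, then for some $0<\gamma\leq1$
\begin{equation}\label{bss}
E^{\rm QM}=NE^{\rm GP}+e_{\rm B}+O(N^{-\gamma}).
\end{equation}
Here $e_{\rm B}=E_{\rm Bog}-4\pi a_*\int(\rgp)^2$, where $E_{\rm Bog}$ is the renormalized zero point energy given explicitly in \cite{BSS}. It depends only on $V$ and $a_*$. Moreover, the spectrum of $H^{(N)}-E^{\rm QM}$ below any fixed bound consists, up to $O(N^{-\gamma})$, of the finite sums
\begin{equation}\label{spec}
\sum_i n_i\omega_i,\qquad n_i\in\{0,1,2,\dots\}.
\end{equation}

Our first theorem drops the conditions on $v_*$. The tail of $v_*$ is measured by
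\begin{equation}\label{tau}
\tau(s)=s\int_{|x|>s}v_*(x)\,dx,\qquad \delta_N=\frac1N\int_{2a_*}^N\tau(s)\,ds.
\end{equation}
These are finite for $s\geq2a_*$, and $\delta_N=o(N)$. For hard spheres $\delta_N=0$.

\begin{thm}[The GP energy to second order]\label{main}
Let $V$ be a regular trap and $v_*$ any interaction. Then, for some $\gamma>0$,
\begin{equation}\label{maineq}
E^{\rm QM}=NE^{\rm GP}+e_{\rm B}+O(N^{-\gamma}+\delta_N).
\end{equation}
The difference $E^{\rm QM}-NE^{\rm GP}$ converges to $e_{\rm B}$ if and only if $\tau(s)\to0$ as $s\to\infty$. In that case the spectrum of $H^{(N)}-E^{\rm QM}$ below any fixed bound is given by \eqref{spec}, up to $O(N^{-\gamma}+\delta_N)$.
\end{thm}

This is a consequence of a comparison theorem that is not restricted to the GP limit. Its energy scale is the bound on the chemical potential used in \cite{LSY},
\begin{equation}\label{mustar}
\mu^*=\inf_{\|\varphi\|_2=1}\Bigl\{\int\bigl(|\nabla\varphi|^2+V|\varphi|^2\bigr)+8\pi Na\|\varphi\|_\infty^2\Bigr\}.
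\end{equation}

\begin{thm}[Universality of the energy]\label{univ}
There are positive constants $\mu_0,c,C$, depending only on $A$, with the following property. Let $N\geq5$, and let $v,v'$ be interactions with the same scattering length $a$. Let $R\geq a$ and $\mu\geq\max\{\mu_0,\mu^*\}$ satisfy
\[
\int_{|x|>R}(v+v')\leq a,\qquad \mu R^3\leq c\,a,
\]
and put
\begin{equation}\label{eps}
\eps=\mu a^2+\frac1a\int_{|x|>2a}|v-v'|\,\min\{\mu|x|^2,1\}\,dx.
\end{equation}
Then
\begin{equation}\label{univeq}
|E_0(v)-E_0(v')|\leq CN\mu\,\eps.
\end{equation}
If $N\eps\leq c$, the same bound holds for $|E_j(v)-E_j(v')|$ whenever $E_j(v)\leq E_0(v)+\mu$.
\end{thm}

If both interactions have range $R$, then $\eps\leq C\mu R^2$, and in the GP limit \eqref{univeq} is $O(1/N)$. On the torus, or for $V=|x|^s$, and with $Na\geq1$, the energy is of order $N\mu^*$ and the mean density $\bar\rho$ is of order $\mu^*/a$. For $R$ of order $a$ the relative error is then $O(\bar\rho a^3)$, however large $Na$ is. This is the order at which the shape of $v$ is predicted to matter \cite{BHH,Tan}. For tails $|x|^{-p}$ with $3<p<5$ the bound is $O(N^{4-p})$ in the GP limit, and Appendix B shows that this is the exact order.

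The error $O(\bar\rho a^3)$ is smaller than the logarithmic term of Wu \cite{Wu}. Let $e_v(\rho)$ be the ground state energy per unit volume in the thermodynamic limit at density $\rho$.

\begin{thm}[The homogeneous gas to third order]\label{hom}\

\noindent{\rm (a)} On the unit torus, for every interaction $v_*$ of finite range,
\begin{equation}\label{wugp}
E^{\rm QM}=4\pi a_*N+e_{\rm B}^{\rm per}-64\pi\Bigl(\frac{4\pi}3-\sqrt3\Bigr)a_*^4\,\frac{\log N}N+o\Bigl(\frac{\log N}N\Bigr),
\end{equation}
where $e_{\rm B}^{\rm per}$ is the constant of \cite{BBCS}, which depends only on $a_*$.

\noindent{\rm (b)} If $v,v'$ vanish for $|x|>R$ and have scattering length $a$, then, with absolute constants,
\begin{equation}\label{thermo}
|e_v(\rho)-e_{v'}(\rho)|\leq C\rho^3a^2R^2\qquad\text{for }\rho R^3\leq c.
\end{equation}
For every interaction of finite range and small $Y=\rho a^3$,
\begin{equation}\label{wu}
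e_v(\rho)\leq4\pi a\rho^2\Bigl(1+\frac{128}{15\sqrt\pi}\sqrt Y+8\Bigl(\frac{4\pi}3-\sqrt3\Bigr)Y\log Y+C_vY\Bigr).
\end{equation}
\end{thm}

For compactly supported $v_*\in L^3$, \eqref{wugp} is the theorem of Caraci, Olgiati, Saint Aubin and Schlein \cite{COSS}. For compactly supported $v\in L^2$, \eqref{wu} is that of Brooks, Oldenburg, Saint Aubin and Schlein \cite{BOSS}. We use both. The term $\sqrt Y$ of Lee, Huang and Yang was established in \cite{YY,FS}. As an upper bound for hard spheres and for general interactions it was obtained only recently \cite{BBCOS1,BBCOS2}. Together with \cite{YY}, \eqref{thermo} gives another proof of that bound.

To prove Theorem \ref{univ} we join $v$ and $v'$ by a path of interactions with constant scattering length. The derivative of the energy along it would vanish if the pair density were a constant multiple of $f^2$, where $f$ is the scattering solution. Section 3 shows that at distance $s$ this is true up to an error of relative order $\mu(s^2+a^2)$. The argument combines Schr\"odinger inequalities for reduced densities, which go back to M.~and T.~Hoffmann-Ostenhof \cite{HO}, with the method of harmonic replacement from elliptic regularity theory \cite{G}. It needs upper bounds on the densities of up to four particles, and these are derived in Section 2. The interpolation is carried out in Section 4. Bose-Einstein condensation is not used.

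\section{Upper Bounds on the Densities}

In Sections 2 and 3 and in Appendix A, $v$ is a \emph{bounded} interaction with scattering length $a$, $N\geq5$, and
\begin{equation}\label{standing}
R\geq a,\quad \int_{|x|>R}v\leq4\pi a,\quad \mu\geq\max\{\mu_0,\mu^*\},\quad \mu R^3\leq ca,
\end{equation}
with $\mu_0$ large and $c$ small. In particular $\mu a^2\leq c$. All constants depend only on $A$, and not on $\sup v$. We write
\[
\xi=\mu^{-1/2},\qquad\bar\rho=\mu/a,\qquad M_k=N\bar\rho^{\,k-1}.
\]

The minimizer $f$ in \eqref{scatt} solves $Tf=0$, where $T=-2\nabla^2+v$. It is radial, positive and nondecreasing. With $g=vf$ one has $1-f=g*(8\pi|x|)^{-1}$ and
\begin{equation}\label{f}
\int g=8\pi a,\qquad8\pi s^2f'(s)=\int_{|x|<s}g,\qquad1-\frac a{|x|}\leq f\leq1.
\end{equation}
Hence $f\geq\frac12$ for $|x|\geq2a$, and $\int_{|x|>2a}v\leq16\pi a$.

\subsection{Upper bound for the chemical potential}

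Let $E^{(k)}$ be the ground state energy of $H^{(k)}$. Since the ground state is positive, this is also the lowest energy when no symmetry is imposed.

\begin{lem}[Chemical potential]\label{chem}
$0\leq E^{(k)}-E^{(k-1)}\leq C\mu$ for $2\leq k\leq N$.
\end{lem}
\begin{proof}
The first inequality holds because $V,v\geq0$. For the second we insert a particle as in \cite[Theorem 3.2]{LSY}. Take a real $\varphi$ for which the expression in \eqref{mustar} is at most $2\mu$. Let $\tilde f=\min\{1,f/f(2a)\}$ and $F=\min_{j<k}\tilde f(x_k-x_j)$, and let $\Psi_0$ be the ground state of $H^{(k-1)}$. On $\Psi_0\,\varphi(x_k)F$ the form of $H^{(k)}-E^{(k-1)}$ equals
\[
\int\Psi_0^2\Bigl(\varphi^2\sum_{j<k}|\nabla_jF|^2+|\nabla_k(\varphi F)|^2+\Bigl(V(x_k)+\sum_{j<k}v(x_k-x_j)\Bigr)\varphi^2F^2\Bigr).
\]
Since $\tilde f\leq2f$ and $|\nabla\tilde f|\leq2|\nabla f|$, this is at most
$2\int(|\nabla\varphi|^2+V\varphi^2)+CNa\|\varphi\|_\infty^2\leq C\mu$.
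The squared norm of the trial function is at least $1-CNa^3\|\varphi\|_\infty^2\geq1-C\mu a^2\geq\frac12$.
\end{proof}

From now on $\Psi$ is a real, normalized, symmetric eigenfunction of $H^{(N)}$ with eigenvalue $E\leq E^{(N)}+3\mu$, and $\langle\,\cdot\,\rangle$ is the expectation with respect to $\Psi^2$. By Lemma \ref{chem} we can fix a constant $C_1\geq1$ such that
\begin{equation}\label{lambda}
E-E^{(N-4)}\leq\lambda:=C_1\mu.
\end{equation}
We put $\xi_0=\lambda^{-1/2}$. By \eqref{standing} we may assume $4a\leq\xi_0\leq\xi\leq\frac14$.

\subsection{The local particle number}

The following is a crude form of the lemma of Dyson \cite{Dyson,LY}.

\begin{lem}[Cost of a close neighbor]\label{dyson}
Let $R\leq b\leq\xi$. For fixed $x_2,\dots,x_N$ and $d_1=\min_{j\geq2}|x_1-x_j|$,
\begin{equation}
-\nabla_1^2+\sum_{j\geq2}v(x_1-x_j)\geq c_0\,ab^{-3}\,1[d_1<b],
\end{equation}
with an absolute constant $c_0>0$.
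\end{lem}
\begin{proof}
Let $u$ be real and $s\geq R$. On a ray from the origin, the substitution $u=f\theta$ gives
\[
\int_0^s(2u'^2+vu^2)\,t^2dt\geq2s^2\frac{f'(s)}{f(s)}\,u(s)^2\geq a\,u(s)^2,
\]
by \eqref{f} and \eqref{standing}. Integrate over directions and average over $b<s<2b$. This bounds $ab^{-3}\int_{b<|x|<2b}u^2$ by $C\int_{|x|<2b}(|\nabla u|^2+vu^2)$. By Poincar\'e's inequality and $a\leq b$, the shell may be replaced by the whole ball $|x|<2b$. Now choose a maximal $b$-separated subset of $\{x_2,\dots,x_N\}$. The balls of radius $2b$ around its points cover $\{d_1<b\}$ and have bounded overlap. Summing over them proves the lemma.
\end{proof}

Put $\eta(x)=e^{-|x|/\xi}$ and
\[
\nu_x=\sum_{j=1}^N\eta(x-x_j),\qquad\tilde\rho(x)=\xi^{-3}\langle\nu_x\rangle.
\]
Let $U$ be the convolution of $1+V$ with a fixed smooth probability density supported in the unit ball, and let $Q=1+U/\mu$. By \eqref{trap}, for $|x-x'|\leq1$ and $\mu_0$ large,
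\begin{equation}\label{Q}
V(x')\leq C\mu Q(x),\qquad Q\leq C(1+V/\mu),\qquad|\nabla\log Q|\leq C\leq\frac1{4\xi}.
\end{equation}

\begin{lem}[Moments]\label{moments}
For $1\leq k\leq4$,
\begin{equation}\label{mom}
\langle\nu_x^k\rangle\leq C\xi^{3k}\bar\rho^{\,k-1}\tilde\rho(x),\qquad\int Q^2\tilde\rho\leq CN.
\end{equation}
\end{lem}
\begin{proof}
Let $\Theta(x_1,\dots,x_N)>0$ be bounded, with $|\nabla\log\Theta|^2\leq4\mu$. The form of $H^{(N)}-E$ on $\Theta\Psi$ equals $\int|\nabla\Theta|^2\Psi^2$. Using $H^{(N-1)}\geq E^{(N-1)}$ for the particles $2,\dots,N$ we obtain
\begin{equation}\label{ims}
\int|\nabla_1(\Theta\Psi)|^2+\Bigl\langle\Theta^2\Bigl(V(x_1)+\sum_{j\geq2}v(x_1-x_j)\Bigr)\Bigr\rangle\leq(\lambda+4\mu)\langle\Theta^2\rangle.
\end{equation}

First take $\Theta^2=\eta(x-x_1)\nu_x^k$ with $1\leq k\leq3$. This is allowed since $|\nabla\nu_x|\leq\nu_x/\xi$. Define $b$ by $c_0ab^{-3}=2(\lambda+4\mu)$. Then $R\leq b\leq\xi$ by \eqref{standing}. Let $d_i$ be the distance from $x_i$ to its nearest neighbor. Lemma \ref{dyson}, \eqref{ims} and the symmetry of $\Psi$ give
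\[
\Bigl\langle\nu_x^k\sum_i\eta(x-x_i)1[d_i<b]\Bigr\rangle\leq\tfrac12\langle\nu_x^{k+1}\rangle.
\]
The points with $d_i\geq b$ are $b$-separated, so they contribute at most $C(\xi/b)^3\leq C\bar\rho\xi^3$ to $\nu_x$. Hence $\langle\nu_x^{k+1}\rangle\leq C\bar\rho\xi^3\langle\nu_x^k\rangle$, which proves the first bound.

Next take $\Theta=\min\{Q(x_1),K\}$. By \eqref{ims} and \eqref{Q}, $\langle\Theta^3\rangle\leq C\langle\Theta^2\rangle$, so $\langle\Theta^2\rangle\leq C$ by H\"older's inequality. Let $K\to\infty$. The second bound follows because $Q(x)^2\leq e^{|x-x_1|/2\xi}Q(x_1)^2$.
\end{proof}

\subsection{The densities of two, three and four particles}

We single out the first two particles and write
\[
x_1=y+r/2,\qquad x_2=y-r/2,\qquad x_j=y+z_j\quad(j\geq3).
\]
On the torus $r$ is lifted to $\R^3$. Let $T$ act on $r$, and put
\begin{equation}
B=-\tfrac12\nabla_y^2+H^{(N-2)}-E^{(N-2)}\geq0,
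\end{equation}
acting on functions of $y,x_3,\dots,x_N$. The Schr\"odinger equation reads
\begin{equation}\label{schr}
(T+B)\Psi=-\W\Psi,\qquad\W=\sum_{j\geq3}W_j+V(x_1)+V(x_2)-(E-E^{(N-2)}),
\end{equation}
where $W_j=v(z_j-r/2)+v(z_j+r/2)$. For $2\leq k\leq4$ define the partial norms
\[
\NN_k[F](r,z_3,\dots,z_k)=\Bigl(\frac{N!}{(N-k)!}\int|F|^2\,dy\,dx_{k+1}\cdots dx_N\Bigr)^{1/2},
\]
and put $w_k=\NN_k[\Psi]$. Thus $w_k^2$ is the $k$-particle density $\rho_k$ of $\Psi$ integrated over common translations. We call $n(r)=w_2(r)^2$ the {\bf pair density}.

By the Feynman-Kac formula the kernel of a Schr\"odinger semigroup increases when a nonnegative potential is dropped. Drop $V$ for the first $k$ particles and all interactions involving them, except those displayed below. Then use $\|e^{-tH^{(N-k)}}\|\leq e^{-tE^{(N-k)}}$, Minkowski's inequality and \eqref{lambda}. Applied to $e^{-tB}$ and to $\Psi=e^{tE}e^{-tH^{(N)}}\Psi$, this gives
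\begin{gather}
\NN_k[e^{-tB}F]\leq e^{\lambda t}P_t\,\NN_k[F],\label{domB}\\
\sqrt{\rho_k}\leq e^{\lambda t}e^{t\nabla^2}\sqrt{\rho_k},\qquad w_k\leq e^{\lambda t}e^{-tT}P_tw_k,\label{dom}\\
w_3\leq e^{\lambda t}e^{-t(T-\frac32\nabla_z^2+W_3)}w_3.\label{dom3}
\end{gather}
Here $P_t$ is the convolution in $(z_3,\dots,z_k)$ with a Gaussian probability measure, which acts on functions of a single $z_j$ as $e^{\frac32t\nabla^2}$. For bounded functions, differentiation of such an inequality at $t=0$ against a test function gives the corresponding differential inequality. Bounded nonnegative subsolutions belong to $H^1_{\rm loc}$.

\begin{lem}[Bounds on the densities]\label{dens}
For $2\leq k\leq4$ and $i<j\leq k$,
\begin{equation}\label{ruelle}
w_k\leq CM_k^{1/2}f(x_i-x_j).
\end{equation}
Moreover, for $|r|\leq\xi_0$,
\begin{equation}\label{Vbound}
\NN_2\bigl[(V(x_1)+V(x_2))\Psi\bigr](r)\leq C\mu M_2^{1/2}f(r).
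\end{equation}
\end{lem}
\begin{proof}
At time $t=\xi^2$ the heat kernel is bounded by $C\xi^{-3}\eta$. Hence \eqref{dom}, Jensen's inequality and Lemma \ref{moments} give
\begin{equation}\label{pointwise}
\rho_k(p_1,\dots,p_k)\leq C\xi^{-3k}\langle\nu_{p_1}\cdots\nu_{p_k}\rangle\leq C\bar\rho^{\,k-1}\sum_{i=1}^k\tilde\rho(p_i).
\end{equation}
It follows that $w_k\leq CM_k^{1/2}$. To obtain the factor $f$ we may take $(i,j)=(1,2)$, by symmetry, and $|r|\leq2a$. By \eqref{dom}, $u(r)=\sup_zw_k(r,z)$ satisfies $(T-\lambda)u\leq0$. The maximum principle, Lemma \ref{maxp} with $\sigma=2a$, gives \eqref{ruelle}.

For \eqref{Vbound} let $Q_K=\min\{Q(y),K\}$ and $u=\NN_2[Q_K\Psi]$. By \eqref{pointwise}, \eqref{Q} and \eqref{mom}, $u\leq CM_2^{1/2}$ for $|r|\leq1$, uniformly in $K$. Since $|\nabla\log Q_K|^2\leq\mu$, the operator $Q_Ke^{t\nabla_y^2/2}Q_K^{-1}$ has norm at most $e^{\mu t}$ on $L^2(dy)$. The derivation of \eqref{dom} therefore gives $(T-\lambda-\mu)u\leq0$, and $u\leq CM_2^{1/2}f$ follows as before. Let $K\to\infty$ and use the first inequality in \eqref{Q}.
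\end{proof}

\section{The Pair Density at Short Distances}

Let $m(s)$ be the mean of $n/f^2$ over the sphere $|r|=s$.

\begin{thm}[The pair density follows the scattering solution]\label{pair}
For $0<s\leq\xi_0$,
\begin{equation}\label{paireq}
|m(s)-m(2a)|\leq CM_2\,\mu\,(s^2+a^2).
\end{equation}
\end{thm}

\begin{proof}
We regard $\Psi$ as a function of $r$ with values in the Hilbert space on which $B$ acts, normed by $\|F(r)\|=\NN_2[F](r)$. Let $\|F\|_{S_s}^2$ be the mean of $\|F(r)\|^2$ over the sphere $|r|=s$, and let $\bar F(s)$ be the mean of $F$ itself. Define the seminorm
\begin{equation}\label{semi}
[F]_s^2=\|F-\bar F(s)\|_{S_s}^2+\bigl\|\min\{1,s^2B\}^{1/2}\bar F(s)\bigr\|^2.
\end{equation}
Traces of $H^1$ functions on spheres depend continuously on the radius, so bounds for almost every $r$ apply to every sphere.

\medskip
\textit{Step 1 (Replacement by a free solution):}
For $2a\leq\sigma\leq\xi_0$ let $T_\sigma$ be $T$ in the ball $|r|<\sigma$ with Dirichlet conditions. In this ball $\W\Psi$ is square integrable, by \eqref{Vbound}. Put
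\[
\Xi^\sigma=(T_\sigma+B)^{-1}\W\Psi=\int_0^\infty e^{-tT_\sigma}e^{-tB}\W\Psi\,dt,\qquad\Phi^\sigma=\Psi+\Xi^\sigma.
\]
By \eqref{schr}, $(T+B)\Phi^\sigma=0$ in the ball, and $\Phi^\sigma=\Psi$ on its boundary. Thus
\[
\Phi^\sigma(r)=\mathbb E_r\Bigl[e^{-\int_0^{t^*}v(r_t)dt}\,e^{-t^*B}\Psi(r_{t^*})\Bigr],
\]
where $r_t$ is Brownian motion with generator $2\nabla^2$ and $t^*$ is its exit time. By \eqref{domB} and \eqref{ruelle}, $\NN_k[\Phi^\sigma]$ is at most $CM_k^{1/2}$ times the solution of $(T-\lambda)u=0$ with boundary value $1$. Lemma \ref{maxp} gives
\begin{equation}\label{Phi}
\NN_k[\Phi^\sigma]\leq CM_k^{1/2}f(r).
\end{equation}

\medskip
\textit{Step 2 (Size of the error):}
We claim that for $|r|\leq\sigma$
\begin{equation}\label{Xi}
\|\Xi^\sigma(r)\|\leq CM_2^{1/2}\bigl(\sqrt{\mu a\sigma}+\mu\sigma^2\bigr).
\end{equation}
The operator $(T_\sigma+B)^{-1}$ preserves positivity. Hence $|\Xi^\sigma|\leq\Xi_0+\sum_{j\geq3}\Xi_j$ pointwise, with
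\[
\Xi_0=(T_\sigma+B)^{-1}\bigl(V(x_1)+V(x_2)+\lambda\bigr)|\Psi|,\qquad\Xi_j=(T_\sigma+B)^{-1}W_j|\Psi|.
\]
By Lemma \ref{dens}, $B\geq0$ and \eqref{decay},
\begin{equation}\label{Xi0}
\|\Xi_0(r)\|\leq CM_2^{1/2}\mu\sigma^2f(r).
\end{equation}
For $\Xi_3$ we use \eqref{ruelle} with the pairs $(1,3)$ and $(2,3)$, which turns $v$ into $g=vf$. Together with \eqref{domB} this gives, for $k=3,4$,
\begin{gather}
\NN_k[\Xi_3]\leq CM_k^{1/2}\,G(r,z_3),\label{Xi3}\\
G=\int_0^\infty e^{\lambda t}e^{-tT_\sigma}e^{\frac32t\nabla_z^2}\bigl(g(z-r/2)+g(z+r/2)\bigr)\,dt.\notag
\end{gather}
The heat kernel has $L^1$ norm $1$ and $L^2$ norm at most $C(t^{-3/4}+1)$. Since $\int g=8\pi a$ and $\lambda\sigma^2\leq1$, Minkowski's inequality and \eqref{decay} yield
\begin{equation}\label{G}
\int G(r,z)\,dz\leq Ca\sigma^2,\qquad\int G(r,z)^2\,dz\leq Ca^2\sigma.
\end{equation}
We expand the square and use the symmetry in $x_3,\dots,x_N$:
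\begin{align*}
\Bigl\|\sum_{j\geq3}\Xi_j(r)\Bigr\|^2&\leq\int\NN_3[\Xi_3]^2\,dz_3+\iint\NN_4[\Xi_3]\,\NN_4[\Xi_4]\,dz_3\,dz_4\\
&\leq CM_3a^2\sigma+CM_4a^2\sigma^4=CM_2(\mu a\sigma+\mu^2\sigma^4).
\end{align*}
With \eqref{Xi0} this proves \eqref{Xi}.

\medskip
\textit{Step 3 (Effect on the pair density):}
Next we show that
\begin{equation}\label{change}
\bigl|\,\|\Phi^\sigma(r)\|^2-\|\Psi(r)\|^2\bigr|\leq CM_2\,\mu\sigma^2f(r)^2
\end{equation}
in two cases: if $2a\leq|r|\leq\sigma$, and if $|r|\leq\sigma=2a$. The left side is the modulus of the inner product of $\Phi^\sigma+\Psi$ with $\Xi^\sigma$. By \eqref{ruelle}, \eqref{Phi} and symmetry it is at most
\[
Cf(r)\Bigl(M_2^{1/2}\|\Xi_0(r)\|+M_3^{1/2}\int\NN_3[\Xi_3]\,dz\Bigr).
\]
In view of \eqref{Xi0} and $M_3a=M_2\mu$, it suffices to prove
\begin{equation}\label{L1}
\int\NN_3[\Xi_3]\,dz\leq CM_3^{1/2}a\sigma^2f(r).
\end{equation}
In the first case $f\geq\frac12$, and this follows from \eqref{Xi3} and \eqref{G}.

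In the second case $f$ may be arbitrarily small. By \eqref{domB} the left side of \eqref{L1} is at most $(T_\sigma-\lambda)^{-1}S$, where $S(r)=\int W_3w_3\,dz$. Choose $0\leq\chi(z)\leq1$, equal to $1$ for $|z|\leq3a$ and to $0$ for $|z|\geq4a$, with $|\nabla^2\chi|\leq Ca^{-2}$. Put $q(r)=\int\chi w_3\,dz$, so that $0\leq q\leq CM_3^{1/2}a^3$. From \eqref{dom3} we have $(T-\frac32\nabla_z^2+W_3-\lambda)w_3\leq0$. Integrating against $\chi$ gives, for $|r|<2a$,
\[
(T-\lambda)q+S\leq\int\bigl((1-\chi)W_3+\tfrac32|\nabla^2\chi|\bigr)w_3\,dz\leq CM_3^{1/2}af(r).
\]
In the last step we used \eqref{ruelle} with the pair $(1,2)$, the fact that $|z\pm r/2|\geq2a$ where $\chi\neq1$, and $\int_{|x|>2a}v\leq16\pi a$. Lemma \ref{maxp}, applied to $u=q+(T_\sigma-\lambda)^{-1}S$, gives $u\leq CM_3^{1/2}a^3f$. Since $q\geq0$, \eqref{L1} follows.

\medskip
\textit{Step 4 (Summing over scales):}
Let $2a\leq s\leq\xi_0$ and $\sigma_i=2^is$, and choose $J$ with $\xi_0/2<\sigma_J\leq\xi_0$. On the sphere of radius $s$,
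\[
\Psi=\Phi^{\sigma_J}+\sum_{i=0}^{J-1}\bigl(\Phi^{\sigma_i}-\Phi^{\sigma_{i+1}}\bigr).
\]
The $i$-th difference is annihilated by $T+B$ in the ball of radius $\sigma_i$, and its boundary value is $-\Xi^{\sigma_{i+1}}$. We apply \eqref{free1} of Appendix A to each term and use \eqref{Xi} and \eqref{ruelle}:
\begin{equation}\label{morrey}
[\Psi]_s\leq CM_2^{1/2}\Bigl(\frac s{\xi_0}+\sum_{i<J}\frac s{\sigma_i}\bigl(\sqrt{\mu a\sigma_i}+\mu\sigma_i^2\bigr)\Bigr)\leq C(M_2\mu)^{1/2}s.
\end{equation}
Both sums are geometric, so no logarithm appears.

\medskip
\textit{Step 5 (Conclusion):}
Let either $2a=s\leq\sigma\leq\xi_0$ or $s\leq\sigma=2a$. Since $\Phi^\sigma=\Psi$ on the sphere of radius $\sigma$, and $f(\sigma)\geq\frac12$, \eqref{free2} gives
\[
\bigl|m(\sigma)-f(s)^{-2}\|\Phi^\sigma\|_{S_s}^2\bigr|\leq4[\Psi]_\sigma^2.
\]
With \eqref{change} and \eqref{morrey} we find $|m(\sigma)-m(s)|\leq CM_2\mu\sigma^2$. The two cases together are \eqref{paireq}.
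\end{proof}

\section{Comparison of Interactions}

\subsection{Interpolation}

\begin{proof}[Proof of Theorem \ref{univ}]
Put $v_0=\min\{v',K\}$ and $v_1=\min\{v,K\}$, with scattering solutions $f_0,f_1$ and scattering lengths $a_0,a_1$. As $K\to\infty$ the forms in \eqref{ham} and \eqref{scatt} increase to those for $v'$ and $v$. By monotone convergence of forms \cite{Simon} and compactness of the resolvents, each eigenvalue converges to the corresponding one for $v'$ or $v$. Likewise $a_0,a_1$ increase to $a$, by weak lower semicontinuity in \eqref{scatt}. In particular the bound $\int_{|x|>2a}v\leq16\pi a$ holds for all interactions. We take $K$ so large that $a_0,a_1\geq a/2$ and $|a_1-a_0|\leq a\eps$.

For $0\leq t\leq1$ define
\begin{equation}\label{path}
f_t=(1-t)f_0+tf_1,\qquad v_t=\frac{(1-t)v_0f_0+tv_1f_1}{f_t}.
\end{equation}
Then $0\leq v_t\leq\max\{v_0,v_1\}$ and $(-2\nabla^2+v_t)f_t=0$. So $f_t$ is the scattering solution of $v_t$, and the scattering length is $a_t=(1-t)a_0+ta_1$. After halving $c$, every $v_t$ satisfies \eqref{standing} with the same $R$ and $\mu$. Differentiation gives
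\begin{equation}\label{h}
f_t^2\,\partial_tv_t=(v_1-v_0)f_0f_1=:h,
\end{equation}
which does not depend on $t$. With $g_i=v_if_i$ we have $h=g_1f_0-g_0f_1$. Since $1-f_i=g_i*(8\pi|x|)^{-1}$,
\begin{equation}\label{hprop}
\int h=8\pi(a_1-a_0),\qquad\int|h|\leq16\pi a,\qquad|h|\leq|v-v'|\ \text{ for }|x|>2a.
\end{equation}

The map $t\mapsto v_t\in L^\infty$ is analytic. Hence $E_j(v_t)$ is continuous and piecewise analytic, and its derivative is $\frac12\int n_t\,\partial_tv_t$, where $n_t$ is the pair density of a real eigenfunction with this eigenvalue. On the torus we set $n_t=0$ outside the unit cube centered at the origin. With $m_t$ defined from $n_t/f_t^2$ as in Section 3,
\begin{equation}\label{fh}
\frac{dE_j(v_t)}{dt}=4\pi(a_1-a_0)\,m_t(2a_t)+\frac12\int_{\R^3}h(r)\Bigl(\frac{n_t(r)}{f_t(r)^2}-m_t(2a_t)\Bigr)dr.
\end{equation}
Suppose that $E_j(v_t)\leq E_0(v_t)+3\mu$. For $|r|\leq\xi_0$ we average over spheres and use Theorem \ref{pair}. For $|r|>\xi_0$, and in the first term, we use $n_t/f_t^2\leq CM_2$, from \eqref{ruelle}. Since $M_2\leq2N\mu/a$, \eqref{hprop} gives
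\begin{equation}\label{deriv}
\Bigl|\frac{dE_j(v_t)}{dt}\Bigr|\leq\frac{CN\mu}a\Bigl(|a_1-a_0|+\int|h|\min\{\mu(|r|^2+a^2),1\}\,dr\Bigr)\leq CN\mu\eps.
\end{equation}

For $j=0$ the supposition always holds. Integrating over $t$ and letting $K\to\infty$ proves \eqref{univeq}. If $E_j(v)\leq E_0(v)+\mu$, then $E_j(v_1)\leq E_0(v_1)+2\mu$ for large $K$. Let $t$ decrease from $1$. As long as the supposition holds, $E_j-E_0$ changes by at most $CN\mu\eps$, which is less than $\mu$ if $N\eps\leq c$. By continuity the supposition holds on all of $[0,1]$, and we conclude as before.
\end{proof}

\subsection{The limit theorems}\label{limits}

\begin{proof}[Proof of Theorem \ref{main}]
Let $v_*'=\ell^{-2}1[|x|<\ell]$. Its scattering length is proportional to $\ell$, and we choose $\ell$ so that it equals $a_*$. Put $v'(x)=N^2v_*'(Nx)$. In Theorem \ref{univ} we can take $\mu$ independent of $N$ and $R$ a constant times $1/N$. Then $\mu R^3/a=O(N^{-2})$. For $N\geq2a_*$,
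\begin{equation}\label{layer}
\int_{|x|>2a_*}v_*\min\{|x|^2,N^2\}\,dx=4a_*^2\int_{|x|>2a_*}v_*+2N\delta_N.
\end{equation}
Hence $N\eps=O(N^{-1}+\delta_N)$, and
\begin{equation}\label{gpuniv}
E_0(v)-E_0(v')=O(N^{-1}+\delta_N).
\end{equation}
Since \eqref{bss} applies to $v'$, this proves \eqref{maineq}.

If $\tau(s)\to0$, then $\delta_N\to0$ and $N\eps\leq c$ for large $N$. Take $\mu$ larger than the given bound on the excitation energy. The second part of Theorem \ref{univ}, used with $v$ and $v'$ in both orders, matches the eigenvalues one by one, and \eqref{spec} carries over from $v'$ to $v$. If $\tau(s)$ does not tend to zero, then $E_0(v)-E_0(v')$ does not either, by Proposition \ref{tails}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{hom}]
For finite range $\delta_N=O(1/N)$. So (a) follows from \eqref{gpuniv} on the torus and from \cite{COSS} applied to $v'$.

For (b), recall that $e_v$ does not depend on the boundary conditions, and rescale a torus of side $L$ to the unit torus. In the original units $\mu^*=8\pi\rho a$, and the condition $\mu\geq\mu_0$ becomes $\mu L^2\geq\mu_0$. Thus $\mu=\mu^*$ is allowed for large $L$. We have $R\geq a$, the condition $\mu R^3\leq ca$ says that $\rho R^3$ is small, and $\eps\leq C\mu R^2$. Dividing \eqref{univeq} by $L^3$ gives \eqref{thermo}. Taking for $v'$ a bounded interaction, to which \cite{BOSS} applies, gives \eqref{wu}.
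\end{proof}

\section{Conclusions}

For repulsive interactions of finite range the scattering length determines the ground state energy up to relative order $\bar\rho a^3$, from the GP limit to the thermodynamic limit. In a regular trap the GP energy with Bogoliubov's correction is exact up to $o(1)$ for precisely those interactions with $\int_{|x|>s}v_*=o(1/s)$.

Several questions remain open. The traps treated here are less general than in \cite{LSY}: Theorem \ref{univ} needs \eqref{trap}, and Theorem \ref{main} inherits the regularity assumed in \cite{BSS}. We have proved that \eqref{univeq} is sharp for power law tails, but not for finite range. Finally, we have not obtained the logarithmic term in a trap, nor the lower bound matching \eqref{wu}. By Theorem \ref{univ} it now suffices to prove either of them for a single interaction of finite range with the given scattering length.

\appendix
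\setcounter{section}{0}
\refstepcounter{section}
\section*{Appendix A}

We prove two facts about $T=-2\nabla^2+v$ in the ball $|r|<\sigma$, where $2a\leq\sigma\leq\xi_0$.

\begin{lem}[Maximum principle]\label{maxp}
We have
\begin{equation}\label{decay}
e^{-tT_\sigma}1\leq2e^{-6t/\sigma^2},\qquad e^{-tT_\sigma}f\leq2e^{-6t/\sigma^2}f.
\end{equation}
Let $0\leq\lambda'\leq2\lambda$ and $\alpha,\beta\geq0$. If $u\in H^1$ satisfies $(T-\lambda')u\leq\alpha f$ in the ball and $u\leq\beta$ on its boundary, then $u\leq C(\beta+\alpha\sigma^2)f$.
\end{lem}
\begin{proof}
Put $\theta=2-|r|^2/\sigma^2$, so that $1\leq\theta\leq2$. Then $T\theta\geq12\sigma^{-2}\geq6\sigma^{-2}\theta$. Since $f'\geq0$,
\[
T(\theta f)=\sigma^{-2}\bigl(12f+8|r|f'\bigr)\geq6\sigma^{-2}\theta f.
\]
These two supersolutions give \eqref{decay}. As $\lambda'\sigma^2\leq2$, we have $T_\sigma-\lambda'>0$ and $(T-\lambda')(\theta f)\geq\sigma^{-2}f$. On the boundary $\theta f\geq\frac12$. Hence $u\leq(2\beta+\alpha\sigma^2)\theta f$.
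\end{proof}

\begin{lem}[Free solutions]
Let $\Phi$ be a solution of $(T+B)\Phi=0$ in the ball, of finite energy. With the notation \eqref{semi}, for $0<s\leq\sigma$,
\begin{gather}
[\Phi]_s\leq C\,\frac s\sigma\,\|\Phi\|_{S_\sigma},\label{free1}\\
0\leq\frac{\|\Phi\|_{S_\sigma}^2}{f(\sigma)^2}-\frac{\|\Phi\|_{S_s}^2}{f(s)^2}\leq\frac{[\Phi]_\sigma^2}{f(\sigma)^2}.\label{free2}
\end{gather}
\end{lem}
\begin{proof}
All the quadratic forms involved are diagonal with respect to the spectral decomposition of $B$ and the expansion in spherical harmonics. We may therefore assume that $B=2k^2\geq0$ is a number and that $\Phi$ is $u(|r|)$ times a spherical harmonic of degree $l$. Here $u$ is the positive solution, regular at $0$, of the radial equation with potential $q=v+2k^2+2l(l+1)/s^2$.

Let $\tilde u$ be the corresponding solution for a potential $\tilde q\leq q$. The Wronskian $s^2(u'\tilde u-u\tilde u')$ vanishes at $0$ and has derivative $\frac12s^2(q-\tilde q)u\tilde u\geq0$. So $u/\tilde u$ is nondecreasing. The choice $\tilde u=f$ gives the first inequality in \eqref{free2} and shows that $u$ is nondecreasing.

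If $l\geq1$, then $[\Phi]_s=\|\Phi\|_{S_s}$. The second inequality in \eqref{free2} is then trivial, and \eqref{free1} follows from the choice $\tilde u=s$.

If $l=0$, then $[\Phi]_s^2=\min\{1,2k^2s^2\}u(s)^2$. For $s\geq\sigma/2$, or $k=0$, \eqref{free1} is clear. Otherwise the choice $\tilde u=\sinh(ks)/s$ gives $u(s)\leq u(\sigma/2)\leq u(\sigma)/\cosh(k\sigma/2)$, and $ks/\cosh(k\sigma/2)\leq2s/\sigma$. Finally, $\psi=u/f$ solves $(s^2f^2\psi')'=k^2s^2f^2\psi$. Since $f$ and $\psi$ are nondecreasing, $\psi'(s)\leq k^2s\,\psi(\sigma)/3$. Thus $\psi(s)\geq(1-k^2\sigma^2/6)\psi(\sigma)$, and
\[
\psi(\sigma)^2-\psi(s)^2\leq\min\{1,2k^2\sigma^2\}\,\psi(\sigma)^2.
\]
This is the second inequality in \eqref{free2}.
\end{proof}

\refstepcounter{section}
\section*{Appendix B}

Here we determine the effect of a slowly decaying interaction. Let $V$ be any trap on $\R^3$ satisfying \eqref{trap}. With $v,v'$ as in Section \ref{limits}, put $\Delta_N=E_0(v)-E_0(v')$. Constants may now depend on $V$ and $v_*$.

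\begin{prop}[Long range tails]\label{tails}\

\noindent{\rm (a)} If $\tau(s)$ does not tend to zero, then $\liminf_{N\to\infty}\Delta_N<0$.

\noindent{\rm (b)} If $v_*(x)=\beta|x|^{-p}$ for large $|x|$, with $3<p<5$, then
\begin{equation}\label{power}
\lim_{N\to\infty}N^{p-4}\Delta_N=-\frac\beta4\iint\frac{\bigl(\rgp(x)-\rgp(y)\bigr)^2}{|x-y|^p}\,dx\,dy.
\end{equation}
\end{prop}

\begin{proof}
For each $N$ we use the path \eqref{path}. We take $K$ so large that the truncation changes the two ground state energies by at most $1/N$, and that $|a_1-a_0|$ and $\int_{|x|>2a}(v-v_1)$ are at most $N^{-3}$. Let $n_t$ be the pair density of the ground state for $v_t$. All limits below are uniform in $t$, as one sees by letting $t$ depend arbitrarily on $N$.

\medskip
\textit{Step 1 (Limit of the pair density):}
Let $X$ be a Lipschitz function on $\R^3$ with values in $[0,1]$, and let $|\theta|\leq1$. The trap $V+1+\theta X$ also satisfies \eqref{trap}. By \eqref{deriv}, $\delta_N=o(N)$, and \eqref{lsy} for $v'$, the ground state energy per particle for $v_t$ in this trap converges to the GP energy. Differentiate the latter at $\theta=0$, as in the proof of \cite[Theorem 1.2]{LSY}. One finds that the expectation of $\bar X=N^{-1}\sum_iX(x_i)$ tends to $\int X\rgp$ in every sequence of states with energy $NE^{\rm GP}+o(N)$ in the trap $V$.

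This applies to the ground state $\Psi$. It also applies to $(1+\bar X)^{1/2}\Psi$, normalized, whose excess energy is $O(1/N)$. Hence $\langle\bar X^2\rangle\to(\int X\rgp)^2$. By polarization the law of $(x_1,x_2)$ converges weakly to $\rgp\otimes\rgp$. So $N^{-2}n_t$ converges weakly, as a measure, to
\[
\ngp(r)=\int\rgp(y+r)\,\rgp(y)\,dy,
\]
which is bounded and uniformly continuous.

By \eqref{dom}, $n_t\leq e^{2\lambda\theta}e^{2\theta\nabla^2}n_t$ for all $\theta>0$. Gaussian convolutions of weakly convergent probability measures converge uniformly. Letting first $N\to\infty$ and then $\theta\to0$, we get
\begin{equation}\label{upper}
N^{-2}n_t\leq\ngp+o(1)\qquad\text{uniformly on }\R^3.
\end{equation}
The total masses agree in the limit, so $N^{-2}n_t\to\ngp$ in $L^1$. Averaging \eqref{paireq} over a shell $\theta<s<2\theta$, and taking the same two limits, gives $N^{-2}m_t(2a_t)\to\ngp(0)$.

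\medskip
\textit{Step 2 (The energy shift):}
Put
\[
D(r)=\ngp(0)-\ngp(r)=\tfrac12\int\bigl(\rgp(y+r)-\rgp(y)\bigr)^2dy.
\]
This function is continuous, is positive for $r\neq0$, and tends to $\ngp(0)$ at infinity. Thus $d=\inf_{|r|\geq1}D(r)>0$.

Integrate \eqref{fh} over $t$, and split the $r$-integral at a small fixed radius $\theta$. The truncation and the first term of \eqref{fh} contribute $O(1/N)$ to $\Delta_N$. By Theorem \ref{pair} and \eqref{layer}, the region $|r|<\theta$ contributes at most
\begin{equation}\label{inner}
\frac CN\Bigl(1+\int_{2a_*}^{\theta N}\tau(s)\,ds\Bigr)
\end{equation}
in absolute value, with $C$ independent of $\theta$. For $|r|>\theta$ and large $N$ we have $v_0=0$, and $f_t\to1$ uniformly, so $h=(1+o(1))v_1$ there.

In case (b), $N^2v(r)=\beta N^{4-p}|r|^{-p}$ for $|r|>\theta$. By the $L^1$ convergence in Step 1, this region contributes
\[
N^{4-p}\Bigl(-\frac\beta2\int_{|r|>\theta}D(r)\,|r|^{-p}\,dr+o(1)\Bigr).
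\]
The bound \eqref{inner} is $O(N^{-1}+\theta^{5-p}N^{4-p})$. Letting $N\to\infty$ and then $\theta\to0$ proves \eqref{power}.

In case (a) we use \eqref{upper} and the identity $N^2\int_{|r|>\theta}v=\tau(\theta N)/\theta$. They show that the region $|r|>\theta$ contributes at most
\[
-\frac d4\,\tau(N)+o(1)\,\frac{\tau(\theta N)}\theta+O(1/N).
\]
Let $\tau^*_N=\sup_{2a_*\leq s\leq N}\tau(s)$. There are $c_1>0$ and arbitrarily large integers $N$ with $\tau(N)\geq c_1\tau_N^*$. Indeed, $\tau(s)/s$ is nonincreasing, so it is enough to look at integer $s$. If $\tau$ is bounded, take $N$ with $\tau(N)\geq\frac12\limsup\tau$. Otherwise take $N$ at which the sequence $\tau(N)$ attains a new maximum. Along these $N$, by \eqref{inner},
\[
\Delta_N\leq\Bigl(C\theta-\frac{c_1d}4+o(1)\Bigr)\tau_N^*.
\]
Since $\tau_N^*$ is eventually positive and is nondecreasing, a small choice of $\theta$ proves (a).
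\end{proof}

\begin{thebibliography}{99}

\bibitem{LSY} E.H. Lieb, R. Seiringer, J. Yngvason, {\it Bosons in a trap: A rigorous derivation of the Gross-Pitaevskii energy functional}, Phys. Rev. A {\bf 61}, 043602 (2000)

\bibitem{NNRT} P.T. Nam, M. Napi\'orkowski, J. Ricaud, A. Triay, {\it Optimal rate of condensation for trapped bosons in the Gross-Pitaevskii regime}, Anal. PDE {\bf 15}, 1585--1616 (2022)

\bibitem{BSS1} C. Brennecke, B. Schlein, S. Schraven, {\it Bose-Einstein condensation with optimal rate for trapped bosons in the Gross-Pitaevskii regime}, arXiv:2102.11052

\bibitem{BBCS} C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, {\it Bogoliubov theory in the Gross-Pitaevskii limit}, Acta Math. {\bf 222}, 219--335 (2019)

\bibitem{BSS} C. Brennecke, B. Schlein, S. Schraven, {\it Bogoliubov theory for trapped bosons in the Gross-Pitaevskii regime}, Ann. Henri Poincar\'e {\bf 23}, 1583--1658 (2022); arXiv:2108.11129

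\bibitem{NT} P.T. Nam, A. Triay, {\it Bogoliubov excitation spectrum of trapped Bose gases in the Gross-Pitaevskii regime}, J. Math. Pures Appl. {\bf 176}, 18--101 (2023)

\bibitem{COSS} C. Caraci, A. Olgiati, D. Saint Aubin, B. Schlein, {\it Third order corrections to the ground state energy of a Bose gas in the Gross-Pitaevskii regime}, arXiv:2311.07433

\bibitem{RT} L. Reichmann, A. Triay, {\it On the spherical symmetry and finite-range assumptions of the interaction potential in the low energy study of dilute Bose gases}, arXiv:2607.00859

\bibitem{BCOPS} G. Basti, S. Cenatiempo, A. Olgiati, G. Pasqualetti, B. Schlein, {\it A second order upper bound for the ground state energy of a hard-sphere gas in the Gross-Pitaevskii regime}, Commun. Math. Phys. {\bf 399}, 1--55 (2023)

\bibitem{BHH} E. Braaten, H.-W. Hammer, S. Hermans, {\it Nonuniversal effects in the homogeneous Bose gas}, Phys. Rev. A {\bf 63}, 063609 (2001)

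\bibitem{Tan} S. Tan, {\it Three-boson problem at low energy and implications for dilute Bose-Einstein condensates}, Phys. Rev. A {\bf 78}, 013636 (2008)

\bibitem{Wu} T.T. Wu, {\it Ground state of a Bose system of hard spheres}, Phys. Rev. {\bf 115}, 1390--1404 (1959)

\bibitem{BOSS} M. Brooks, J. Oldenburg, D. Saint Aubin, B. Schlein, {\it Third order upper bound for the ground state energy of the dilute Bose gas}, arXiv:2506.04153

\bibitem{YY} H.-T. Yau, J. Yin, {\it The second order upper bound for the ground energy of a Bose gas}, J. Stat. Phys. {\bf 136}, 453--503 (2009)

\bibitem{FS} S. Fournais, J.P. Solovej, {\it The energy of dilute Bose gases}, Ann. of Math. {\bf 192}, 893--976 (2020); {\it II: the general case}, Invent. Math. {\bf 232}, 863--994 (2023)

\bibitem{BBCOS1} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, {\it The Lee-Huang-Yang energy for a dilute gas of hard spheres: an upper bound}, arXiv:2603.13084

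\bibitem{BBCOS2} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, {\it Lee-Huang-Yang energy for dilute Bose gases: an upper bound for general potentials}, arXiv:2609.25314

\bibitem{HO} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, {\it ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules}, Phys. Rev. A {\bf 16}, 1782--1785 (1977)

\bibitem{G} M. Giaquinta, {\it Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983

\bibitem{Dyson} F.J. Dyson, {\it Ground-state energy of a hard-sphere gas}, Phys. Rev. {\bf 106}, 20--26 (1957)

\bibitem{LY} E.H. Lieb, J. Yngvason, {\it Ground state energy of the low density Bose gas}, Phys. Rev. Lett. {\bf 80}, 2504--2507 (1998)

\bibitem{Simon} B. Simon, {\it A canonical decomposition for quadratic forms with applications to monotone convergence theorems}, J. Funct. Anal. {\bf 28}, 377--385 (1978)

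\end{thebibliography}
\end{document}
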